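\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\col}[2]{\begin{pmatrix}#1\\#2\end{pmatrix}}
\newcommand{\tU}{\widetilde U}
\newcommand{\hM}{\widehat M}

\begin{document}

\title{Non-isometric manifolds with the same wave data\\ on disjoint sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth compact Riemannian manifold is not determined by the waves which are emitted from one open part
of its boundary and recorded, for all time, on a disjoint part. We give arbitrarily large families of
counterexamples in every dimension $n\ge2$, among them spherical shells with a radial speed of sound,
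and their analogues for interior data on closed manifolds. This settles in the negative Gel'fand's
inverse problem with disjoint data.
\end{abstract}

\section{Introduction}\label{sec:intro}

Gel'fand's inverse problem \cite{Ge}, in its dynamical form, asks whether a compact Riemannian manifold
can be recovered by sending waves into it from the boundary and recording the response. Belishev and
Kurylev \cite{BK} showed that it can, by a method which relies on Tataru's unique continuation theorem
\cite{Ta}. It is enough to place the sources and the receivers on one and the same open piece of the
boundary, see \cite{KKL}, or of the interior, see \cite{HLOS}.

Much less is known when the sources occupy an open set $S$ and the receivers a disjoint open set $R$.
Lassas and Oksanen proved uniqueness when the closures of $S$ and $R$ meet, and also when one has the data
for all pairs among three open sets \cite{LO1}. For $\overline S\cap\overline R=\emptyset$ they proved it
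\cite{LO2} assuming that the wave equation is exactly controllable from $S$, or that the normalized
Dirichlet eigenfunctions $\phi$ and their eigenvalues $\lambda$ obey the Hassell--Tao bound
\begin{equation}\label{eq:HT}
\lambda\le C\,\|\partial_\nu\phi\|^2_{L^2(S)} .
\end{equation}
A counterpart for closed manifolds, which applies to Anosov surfaces, was obtained in \cite{LNOY}.
As far as we know, it has remained open whether any such assumption is needed. Daud\'e, Kamran and
Nicoleau \cite{DKN1,DKN2} found counterexamples for disjoint data at \emph{one fixed frequency}, using
isospectral potentials on an interval \cite{PT}. Their metrics depend on the chosen frequency, whereas the
wave data contain all frequencies at once.

Here is the precise question. Let $(M,g)$ be a smooth compact connected manifold of dimension $n\ge2$ with
smooth boundary, and let $S,R\subset\partial M$ be non-empty open sets with disjoint closures. For
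$\varphi\in C_0^\infty((0,\infty)\times S)$, solve
\begin{equation}\label{eq:wave}
\partial_t^2u-\Delta_gu=0,\qquad u|_{(0,\infty)\times\partial M}=\varphi,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,
\end{equation}
and put $\Lambda_{S,R}\,\varphi:=\partial_\nu u|_{(0,\infty)\times R}$, where $\nu$ is the outer unit normal.
Does the operator $\Lambda_{S,R}$ determine $(M,g)$ up to isometry?

We show that it does not, even if $S\cup R=\partial M$ and both the conformal class and the metric near the
boundary are given (Theorem~\ref{thm:main}). Uniqueness also fails on closed manifolds
(Theorem~\ref{thm:double}), and it fails for sets $S$ and $R$ at an arbitrarily small distance from each
other (section~\ref{sec:more}).

Our starting point is the construction of Levitin, Parnovski and Polterovich \cite{LPP}. They glue a block
to its mirror image along one or the other of two sides, and prove that the two resulting domains are
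isospectral if one outer side carries the Dirichlet condition and the other the Neumann condition.
Problem \eqref{eq:wave} has no Neumann part, so their theorem does not apply to it directly. We use such
pairs as new blocks and reflect once more. This converts a coincidence of mixed problems into a coincidence
of Dirichlet ones, and the procedure can be iterated.

\section{Basic example}\label{sec:basex}

Fix a closed connected Riemannian manifold $(N,h)$ of dimension $n-1$. A \emph{block} of length $\ell$ is a
smooth positive function $K$ on $[0,\ell]$ which equals $1$ near both endpoints. It defines the cylinder
\[
M(K):=\bigl([0,\ell]\times N,\ K(x)^2(dx^2+h)\bigr),\qquad S:=\{0\}\times N,\qquad R:=\{\ell\}\times N .
\]
We write $K^*(x):=K(\ell-x)$ for the mirror image of $K$. Juxtaposition of blocks always means
concatenation: $KL$ is $K$ followed by $L$. Thus $(KL)^*=L^*K^*$.

If $-\Delta_hY=\mu Y$, the equation $-\Delta u=\lambda u$ for $u=v(x)Y$ on $M(K)$ becomes
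\begin{equation}\label{eq:ode}
v'=K(x)^{2-n}\,w,\qquad w'=\bigl(\mu K(x)^{n-2}-\lambda K(x)^n\bigr)v .
\end{equation}
Define the transfer matrix of $K$ by requiring that, for all solutions of \eqref{eq:ode},
\[
\col{v(0)}{w(0)}=T(K)\col{v(\ell)}{w(\ell)},\qquad T(K)=\mat abcd .
\]
Its entries are entire functions of $(\lambda,\mu)$, and equalities between entries will mean equalities
of functions. It suffices to check them for $\lambda<0$ and $\mu\ge0$. In this range $(vw)'>0$ for every
non-zero real solution, so $vw$ vanishes at most once. Applying this to the solutions with data $(1,0)$ and
$(0,1)$ at $x=\ell$, we get
\begin{equation}\label{eq:signs}
a>0,\quad d>0,\quad b\ne0,\quad c\ne0\qquad\text{for }\lambda<0,\ \mu\ge0 .
\end{equation}
The system \eqref{eq:ode} has zero trace, so $ad-bc=1$. If $(v,w)$ solves it for $K$, then
$(v(\ell-x),-w(\ell-x))$ solves it for $K^*$. Hence
\begin{equation}\label{eq:rules}
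T(KL)=T(K)T(L),\qquad T(K^*)=\mat dbca .
\end{equation}

\begin{lem}\label{lem:cyl}
Let $U$ and $\tU$ be blocks of the same length $\ell$.
\begin{itemize}
\item[\rm(i)] The cylinders $M(U)$ and $M(\tU)$ have the same operator $\Lambda_{S,R}$ if and only if the
entries $b$ of $T(U)$ and $T(\tU)$ agree whenever $\mu$ is an eigenvalue of $-\Delta_h$. The same holds for
$\Lambda_{R,S}$.
\item[\rm(ii)] If $M(U)$ and $M(\tU)$ are isometric, then $\tU=U$ or $\tU=U^*$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The solution of \eqref{eq:wave} is smooth. By conservation of energy after the source is switched off,
each of its derivatives is bounded in time. So for $z>0$ the Laplace transform
$\hat u=\int_0^\infty e^{-zt}u\,dt$ is a smooth solution of $-\Delta\hat u=-z^2\hat u$ with boundary value
$\hat\varphi$. Let $Y_j$ be an orthonormal basis of eigenfunctions on $N$, with eigenvalues $\mu_j$.
The function $v(x)=\langle\hat u(x,\cdot),Y_j\rangle$ solves \eqref{eq:ode} with $\lambda=-z^2$ and
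$\mu=\mu_j$, and $v(\ell)=0$. Therefore $v(0)=b\,w(\ell)=b\,v'(\ell)$, that is,
\begin{equation}\label{eq:symbol}
\bigl\langle\widehat{\Lambda_{S,R}\,\varphi},Y_j\bigr\rangle=\frac{\langle\hat\varphi,Y_j\rangle}{b(-z^2,\mu_j)} .
\end{equation}
As the Laplace transform is injective, the functions $b(\cdot,\mu_j)$ determine $\Lambda_{S,R}$. Conversely,
take $\varphi=\chi(t)Y_j$ with $\chi\ge0$, $\chi\not\equiv0$. Then \eqref{eq:symbol} gives
$b(\lambda,\mu_j)$ for $\lambda<0$, and hence for all $\lambda$. Exchanging $S$ and $R$ amounts to passing
to the mirror image, which does not change $b$.

(ii) An isometry permutes the two boundary components. Replacing $\tU$ by $\tU^*$ if necessary, we may
assume that it takes $S$ to $S$. In $M(U)$, the points at distance $\rho=\int_0^xU$ from $S$ form the slice
$\{x\}\times N$, whose volume is $U(x)^{n-1}\Vol(N)$. Thus $U$ and $\tU$ coincide as functions of $\rho$.
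Since $dx=d\rho/U$, they coincide as functions of $x$.
\end{proof}

Now take any block $K\ne K^*$. By \eqref{eq:rules},
\begin{equation}\label{eq:LPP}
T(KK^*)=\mat{ad+bc}{2ab}{2cd}{ad+bc},\qquad T(K^*K)=\mat{ad+bc}{2bd}{2ac}{ad+bc}.
\end{equation}
The zeros of a diagonal entry are the eigenvalues of a problem with the Dirichlet condition at one end and
the Neumann condition at the other. So the equality of the diagonals in \eqref{eq:LPP} is the form which the
main theorem of \cite{LPP} takes for our cylinders. What we need is an equality \emph{off} the diagonal, and
the next lemma turns one into the other.

\begin{lem}\label{lem:rev}
Let $q$ be odd, and let $V_1,\dots,V_q$ be blocks whose transfer matrices have the same diagonal. Then the
transfer matrices of the alternating chains
\[
U=V_1V_2^*V_3\cdots V_{q-1}^*V_q\qquad\text{and}\qquad\tU=V_qV_{q-1}^*\cdots V_3V_2^*V_1
\]
have the same off-diagonal entries.
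\end{lem}

\begin{proof}
Let $\lambda<0$ and $\mu\ge0$. Write $T_j=T(V_j)$, and let $\alpha,\beta>0$ be the common upper and lower
diagonal entries. Put $D=\mathrm{diag}(\sqrt{\beta/\alpha},\sqrt{\alpha/\beta})$. Then $T(V_j^*)=DT_jD$ by
\eqref{eq:rules}. Since $U^*=V_q^*V_{q-1}\cdots V_2V_1^*$, we obtain
\[
T(\tU)=T_qDT_{q-1}D\cdots DT_1,\qquad T(U^*)=DT_qDT_{q-1}D\cdots DT_1D=D\,T(\tU)\,D .
\]
Neither the map $X\mapsto DXD$ nor the passage from $T(U)$ to $T(U^*)$ affects the off-diagonal entries.
\end{proof}

Put
\begin{equation}\label{eq:Vpm}
V_+:=KKK^*,\qquad V_-:=K^*KK,
\end{equation}
and form the following two chains of nine blocks:
\begin{align*}
U&:=V_+V_+^*V_-=K\,K\,K^*\ K\,K^*K^*\ K^*K\,K,\\
\tU&:=V_-V_+^*V_+=K^*K\,K\ K\,K^*K^*\ K\,K\,K^* .
\end{align*}

\begin{thm}\label{thm:basic}
The manifolds $M(U)$ and $M(\tU)$ have the same operator $\Lambda_{S,R}$ and are not isometric.
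\end{thm}

\begin{proof}
By \eqref{eq:LPP}, both $T(V_+)=T(K)T(KK^*)$ and $T(V_-)=T(K^*K)T(K)$ have the diagonal entries
\[
a(ad+bc)+2bcd\qquad\text{and}\qquad d(ad+bc)+2abc .
\]
Lemmas~\ref{lem:rev} and \ref{lem:cyl}(i) give the first claim. The chains $U$, $U^*$ and $\tU$ begin with
$KK$, $K^*K^*$ and $K^*K$ respectively. They are therefore distinct, and Lemma~\ref{lem:cyl}(ii) gives the
second claim.
\end{proof}

\section{Main construction}\label{sec:main}

To obtain more than two manifolds, we keep track of the diagonal and the off-diagonal entries together.
Let $I$ be a finite set. A family of pairwise distinct blocks $V(s,\tau)$ of equal length, indexed by
$s\in I$ and $\tau\in\{+,-\}$, will be called an \emph{array over $I$} if
\begin{equation}\label{eq:array}
T(V(s,\tau))=\mat{a_s}{b_\tau}{c_\tau}{d_s},
\end{equation}
that is, if the diagonal depends only on $s$ and the off-diagonal part only on $\tau$.
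By \eqref{eq:LPP}, for any $K\ne K^*$ the pair $KK^*$, $K^*K$ is an array over a one-point set.

\begin{lem}\label{lem:step}
If $V$ is an array over $I$, then
\[
W\bigl((s,r),\tau\bigr):=V(s,r)\,V(s,\tau)^*\,V(s,-r),\qquad s\in I,\quad r,\tau\in\{+,-\},
\]
is an array over $I\times\{+,-\}$. None of its blocks equals its own mirror image.
\end{lem}

\begin{proof}
All the matrices \eqref{eq:array} have determinant one, so $p:=a_sd_s=1+b_\tau c_\tau$ depends neither on
$s$ nor on $\tau$. For any signs $i,j,k$, we have by \eqref{eq:rules}
\[
T\bigl(V(s,i)V(s,j)^*\bigr)=\mat{p+b_ic_j}{a_s(b_i+b_j)}{d_s(c_i+c_j)}{p+c_ib_j},
\]
and hence
\[
T\bigl(V(s,i)V(s,j)^*V(s,k)\bigr)=
\mat{a_s(p+b_ic_j+b_ic_k+b_jc_k)}{p(b_i+b_j+b_k)+b_ic_jb_k}
{p(c_i+c_j+c_k)+c_ib_jc_k}{d_s(p+c_ib_j+c_ib_k+c_jb_k)} .
\]
Substitute $(i,j,k)=(r,\tau,-r)$ and use $b_+c_+=b_-c_-=p-1$. In both cases $\tau=r$ and $\tau=-r$ the
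result is
\[
T\bigl(W((s,r),\tau)\bigr)=
\mat{a_s(2p-1+2b_rc_{-r})}{2p\,b_\tau+(2p-1)b_{-\tau}}
{2p\,c_\tau+(2p-1)c_{-\tau}}{d_s(2p-1+2b_{-r}c_r)} ,
\]
which has the required form.

The blocks of $V$ are distinct. So the first third of $W((s,r),\tau)$ determines $(s,r)$, and the middle
third determines $\tau$. Thus the blocks of $W$ are distinct too. Finally, if $W((s,r),\tau)$ were equal to
its mirror image, we would have $V(s,\tau)^*=V(s,\tau)$ and $V(s,-r)^*=V(s,r)$. As $\tau=\pm r$, this would
give $V(s,r)=V(s,-r)$, a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $(N,h)$ be any closed connected manifold of dimension $n-1\ge1$, let $\ell>0$, and let $k\ge1$.
Every $C^\infty$ neighbourhood of the product metric on $[0,\ell]\times N$ contains $2^{k-1}$ pairwise
non-isometric metrics with the same operators $\Lambda_{S,R}$ and $\Lambda_{R,S}$, where $S$ and $R$ are the
two boundary components. These metrics are conformal to the product metric and equal to it near the boundary.
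\end{thm}

\begin{proof}
Choose a block $K\ne K^*$ of length $\ell/(2\cdot3^k)$, as close to the constant $1$ as required. Start from
the array $KK^*$, $K^*K$ and apply Lemma~\ref{lem:step} $k$ times. We obtain an array $V$ over $\{+,-\}^k$
whose blocks have length $\ell$ and are concatenations of copies of $K$ and $K^*$.

The $2^k$ distinct blocks $U_s:=V(s,+)$ have the same off-diagonal entries. By Lemma~\ref{lem:cyl}(i), the
cylinders $M(U_s)$ have the same operators $\Lambda_{S,R}$ and $\Lambda_{R,S}$. By Lemma~\ref{lem:cyl}(ii),
an isometry class contains at most two of them.
\end{proof}

The doubling of the number of words at each step resembles Horowitz's construction \cite{Ho} of
non-conjugate words with equal traces in $SL_2$. An identity between traces would not be enough for us,
since the data \eqref{eq:symbol} depend on an individual matrix entry. We also mention that metrics obtained
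by moving identical strips over a flat background appear in \cite{HKLV}, where they have equal length spectra.

\section{Doubles and closed manifolds}\label{sec:double}

So far we have used only the entry $b$. We now use $c$ as well, and treat interior data. The argument
rests on splitting functions into even and odd parts under a reflection, as in \cite[section 4]{LPP}.

In this section $(N,h)$ is compact and connected, and may have a smooth boundary. Given a block $U$ of length
$\ell$, extend it to an even $2\ell$-periodic function, still denoted by $U$, and define the \emph{double}
\[
\hM(U):=\bigl((\mathbb R/2\ell\mathbb Z)\times N,\ U(x)^2(dx^2+h)\bigr).
\]
Fix $0<\delta<\ell/2$ and put
\[
\mathcal S:=(-\delta,\delta)\times N,\qquad\mathcal R:=(\ell-\delta,\ell+\delta)\times N .
\]
For a smooth function $F$ with compact support in $(0,\infty)\times\mathcal S$, let $u$ solve
$\partial_t^2u-\Delta u=F$ with zero initial data, and with the Dirichlet condition if
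$\partial N\neq\emptyset$. The \emph{source-to-solution operator} is
$L_{\mathcal S,\mathcal R}F:=u|_{(0,\infty)\times\mathcal R}$. For closed manifolds, these are the data
considered in \cite{LNOY}.

\begin{thm}\label{thm:double}
Let $U$ and $\tU$ be blocks of length $\ell$ which coincide on $[0,\delta]\cup[\ell-\delta,\ell]$ and whose
transfer matrices have the same off-diagonal entries.
\begin{itemize}
\item[\rm(i)] The doubles $\hM(U)$ and $\hM(\tU)$ have the same operator $L_{\mathcal S,\mathcal R}$.
\item[\rm(ii)] If $\partial N\ne\emptyset$, they have the same operator $\Lambda_{S,R}$ for
$S=(-\delta,\delta)\times\partial N$ and $R=(\ell-\delta,\ell+\delta)\times\partial N$.
\item[\rm(iii)] If $h$ has constant scalar curvature and the blocks $U$, $U^*$, $\tU$ are distinct, then the
doubles are not isometric.
\end{itemize}
\end{thm}

\begin{proof}
(i) The solution and its derivatives grow at most linearly in time, so we may again take the Laplace
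transform. Put $\lambda=-z^2$, and let $Y$ be an eigenfunction on $N$ with eigenvalue $\mu$, satisfying the
Dirichlet condition if $\partial N\ne\emptyset$. The periodic functions
$v(x)=\langle\hat u(x,\cdot),Y\rangle$ and $f(x)=\langle\hat F(x,\cdot),Y\rangle$ satisfy
\[
v'=U^{2-n}w,\qquad w'=(\mu U^{n-2}-\lambda U^n)v-U^nf .
\]
We must show that $v$ on $(\ell-\delta,\ell+\delta)$ does not change when $U$ is replaced by $\tU$.

Let $T_x$ be the matrix which takes the data at $x$ of a solution of the homogeneous system to its data at
$0$. Variation of constants gives
\begin{equation}\label{eq:duhamel}
\mat abcd\col{v(\ell)}{w(\ell)}-\col{v(0)}{w(0)}
=-\int_0^\delta T_x\col0{U(x)^nf(x)}dx=:\col\xi\eta ,
\end{equation}
where the matrix on the left is $T(U)$. The right-hand side involves $U$ only on $[0,\delta]$, so it is the
same for both blocks.

Since $U$ is even, the even and odd parts of $v$ solve the equation with the even and odd parts of $f$, and
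we may treat them separately. In the even case $w(0)=w(\ell)=0$, and the second row of \eqref{eq:duhamel}
reads $c\,v(\ell)=\eta$. In the odd case $v(0)=v(\ell)=0$, and the first row reads $b\,w(\ell)=\xi$.
By \eqref{eq:signs}, in either case the data $(v(\ell),w(\ell))$ are the same for both blocks. On
$(\ell-\delta,\ell+\delta)$ the two differential equations coincide, and therefore so do their solutions.

(ii) Extend $\varphi$ to a smooth function $\Phi$ with compact support in $(0,\infty)\times\mathcal S$.
If $u$ solves \eqref{eq:wave}, then $u-\Phi$ vanishes on the boundary and solves the wave equation with
source $F=-(\partial_t^2-\Delta)\Phi$. This source is the same for both metrics, because they agree on
$\mathcal S$. On $\mathcal R$ we have $u=u-\Phi=L_{\mathcal S,\mathcal R}F$, and the metrics agree there
too. The claim follows from (i).

(iii) Let $\kappa_0$ be the scalar curvature of $h$, and put $\psi=\log U$. The scalar curvature of $\hM(U)$ is
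\[
\kappa(x)=e^{-2\psi}\bigl(\kappa_0-2(n-1)\psi''-(n-1)(n-2)\psi'^2\bigr).
\]
Near $x=0$ we have $\psi=0$ and $\kappa=\kappa_0$. If $\kappa$ were constant, uniqueness for ordinary
differential equations would give $U\equiv1$, contrary to $U\ne U^*$. So $\kappa'(x_0)\ne0$ for some $x_0$.

The slice $\{x_0\}\times N$ is a connected component of a level set of $\kappa$, and $d\kappa\ne0$ on it.
An isometry onto $\hM(\tU)$ must take it to a set with the same two properties, that is, to a slice
$\{x_1\}\times N$. The geodesics normal to a slice are the lines in the $x$ direction. Hence the isometry
takes all slices to slices, and preserves arc length along these lines. Comparing the volumes of the slices
as in Lemma~\ref{lem:cyl}(ii), we find $\tU(x_1\pm x)=U(x_0+x)$ for one choice of sign. As $U$ is even,
\[
\tU(x)=U(x+x_2)\qquad\text{for some }x_2 .
\]
Let $P$ be the least period of $U$. Both $U$ and $\tU$ are even, so $2x_2\in P\mathbb Z$. Also
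$2\ell\in P\mathbb Z$, while $\ell\notin P\mathbb Z$ because $U(x+\ell)=U^*(x)$. Thus $x_2$ is congruent
to $0$ or $\ell$ modulo $P$. This means that $\tU=U$ or $\tU=U^*$, a contradiction.
\end{proof}

The blocks $U_s$ from the proof of Theorem~\ref{thm:main} all equal $1$ near the endpoints, and
$U_s\ne U_s^*$ by Lemma~\ref{lem:step}. Taking for $N$ a round sphere and choosing $\delta$ small, we obtain
in every dimension $n\ge2$ arbitrarily many pairwise non-isometric \emph{closed} manifolds with the same
operator $L_{\mathcal S,\mathcal R}$.

\section{Necessary conditions for equality of the data}\label{sec:necess}

We return to the cylinders of section~\ref{sec:basex} and record some information which $\Lambda_{S,R}$ does
contain. For the recovery of spectral data from $\Lambda_{S,R}$ on general manifolds, see \cite{LO1,LO2}.

\begin{thm}
If two cylinders $M(U)$ and $M(\tU)$ of the same length have the same operator $\Lambda_{S,R}$, then their
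Dirichlet spectra coincide, counting multiplicities. In particular, their volumes are equal.
\end{thm}

\begin{proof}
By separation of variables, the Dirichlet spectrum is the union over $j$ of the sets of zeros of
$b(\cdot,\mu_j)$, each zero being counted once for each $j$. These sets coincide by Lemma~\ref{lem:cyl}(i).
The statement on volumes follows from Weyl's law.
\end{proof}

Another necessary condition comes from \cite{LO2}: the bound \eqref{eq:HT} cannot hold for both manifolds of
a counterexample. Its failure can be seen directly when $\max U>1$. Use a fixed test function supported in
$\{U>1\}$ in the Rayleigh quotient
\[
\frac{\int_0^\ell U^{n-2}(v'^2+\mu v^2)\,dx}{\int_0^\ell U^nv^2\,dx}.
\]
It shows that the lowest Dirichlet eigenvalue in the mode $\mu$ satisfies $\lambda\le\theta\mu+C$ with
$\theta<1$. Near the boundary $U=1$, so for large $\mu$ the eigenfunction is there a multiple of
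$\sinh(\sqrt{\mu-\lambda}\,\rho)\,Y$, where $\rho$ is the distance to the boundary. After normalization, its
normal derivative is exponentially small in $\sqrt\mu$ on both $S$ and $R$.

\section{More examples}\label{sec:more}

We now specialize the constructions to three settings of independent interest.

\medskip
\noindent{\bf Example 1. Radial speeds of sound. }
Let $N$ be the unit sphere and put $x=\log|X|$ for $X\in\mathbb R^n$. Then $M(U_s)$ is the shell
$\{1\le|X|\le e^\ell\}$ with the isotropic metric
\[
\gamma_s^{-2}|dX|^2,\qquad\gamma_s(X)=\frac{|X|}{U_s(\log|X|)} .
\]
The sources fill one boundary sphere and the receivers fill the other. For $n\ge3$ these manifolds are
simply connected.

The same speeds work for the acoustic equation $\partial_t^2u=\gamma_s^2\Delta u$ with the Euclidean
Laplacian. Indeed, the substitution $u=e^{-(n-2)x/2}v(x)Y$ turns $-\gamma_s^2\Delta u=\lambda u$ into
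\[
v''=\bigl(\mu+\tfrac14(n-2)^2-\lambda U_s^2\bigr)v .
\]
This is \eqref{eq:ode} for $n=2$ with a shifted value of $\mu$, and the blocks $U_s$ do not depend on the
dimension. Formula \eqref{eq:symbol} holds with the corresponding entry $b$ and an extra factor
$e^{-n\ell/2}$, both independent of $s$.

\medskip
\noindent{\bf Example 2. Sources and receivers which almost touch. }
Let $m\ge1$ and $q=4m+3$, and take the blocks \eqref{eq:Vpm} with $K$ of length $\ell/(3q)$. Apply
Lemma~\ref{lem:rev} with $V_{2m+1}=V_-$ and $V_j=V_+$ for all other $j$. The block $V_-$ stands in position
$2m+1$ in $U$ and in position $2m+3$ in $\tU$, so $U\ne\tU$. Both chains begin with $V_+$, while $U^*$ begins
with $V_+^*\ne V_+$. Moreover, $U$ and $\tU$ agree in their first $2m$ and last $2m$ positions.

Let $N$ be a Euclidean ball of dimension $n-1$. All three parts of Theorem~\ref{thm:double} apply, with
$\delta=2m\ell/q$. We obtain two non-isometric metrics with the same $\Lambda_{S,R}$ on an annulus if $n=2$,
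and on a solid torus, whose boundary is connected, if $n\ge3$. The sets $S$ and $R$ cover the boundary except
over two intervals of length $3\ell/q$ in $x$. Taking $K$ close to $1$ and $m$ large, we make both the
distance from $S$ to $R$ and the measure of the unused boundary as small as we like. So the hypothesis
$\overline S\cap\overline R\ne\emptyset$ of \cite{LO1} cannot be replaced by the smallness of these two
quantities.

\medskip
\noindent{\bf Example 3. Elliptic, parabolic and fractional problems. }
The computation leading to \eqref{eq:symbol} is valid for every complex $\lambda$ outside the Dirichlet
spectrum. Hence the cylinders of Theorem~\ref{thm:main} have the same Dirichlet-to-Neumann map from $S$ to
$R$ for $-\Delta u=\lambda u$ at all such frequencies simultaneously; compare with \cite{DKN1,DKN2}.

For the closed manifolds of section~\ref{sec:double}, the proof of Theorem~\ref{thm:double}(i) shows that
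the operators
\[
\mathbf 1_{\mathcal R}\,(-\Delta-\lambda)^{-1}\,\mathbf 1_{\mathcal S}:L^2(\mathcal S)\to L^2(\mathcal R)
\]
coincide for $\lambda<0$. They are meromorphic in $\lambda$, so their residues coincide too. Therefore
$\mathbf 1_{\mathcal R}\,G(-\Delta)\,\mathbf 1_{\mathcal S}$ is the same for all the metrics whenever the
function $G$ is bounded on their spectra. This covers the heat semigroup, and also $(-\Delta)^{-\alpha}$,
$0<\alpha<1$, on functions of mean zero. In particular, uniqueness in the fractional Calder\'on problem on
closed manifolds, proved in \cite{FGKU} for $\mathcal S=\mathcal R$, does not extend to disjoint sets.

\section{Can one see through a ball?}\label{sec:ball}

Our counterexamples rely on separation of variables, and each of them is a product with an interval or a
circle as a smooth manifold. We do not know whether disjoint boundary data determine a smooth metric on a
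ball, or whether disjoint interior data determine one on a sphere.

The manifolds in each of our families are made of the same pieces in a different order, and the families are
finite. It remains to be seen whether $\Lambda_{S,R}$ can stay constant along a non-trivial continuous
deformation of the metric.

\end{document}
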